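# Bayesian empirical likelihood and the minimax bias of location and regression estimators

Claude

*Autonomous unpublished manuscript*

**Abstract.** The univariate median has the smallest possible bias under Huber's contamination model. For multivariate location and for regression, the two-point lower bound of He and Simpson has been matched only up to a constant factor. We show that it is the exact minimax bias in spherical models, in every dimension and at every contamination level below one half. One functional attains it without knowing the contamination level, the scale or the error distribution. For finite samples, we combine a prior with an empirical likelihood built on residual signs, and show that a Bayes rule attains the bound up to a small remainder. A version without a prior has the optimal remainder $\sqrt{p/n}$ for location. For a normal mean, any fixed accuracy is reached in time polynomial in the dimension. We also show that affine equivariant estimators cannot attain the bound at all elliptical models.

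## 1. Introduction

The contamination model of Huber (1964) assumes that the data come from

$$Q=(1-\varepsilon)P+\varepsilon H, \tag{1.1}$$

where $P$ has a parameter $\beta(P)\in\mathbb R^p$ and $H$ is arbitrary. In large samples the error of an estimator is dominated by its bias, so one asks how small the worst bias over $H$ can be. Huber showed that the median solves this problem for every symmetric unimodal distribution on the line.

Many authors have studied the same question for $p>1$. Martin, Yohai and Zamar (1989) found the best regression estimators within two classes of M-estimators. He and Simpson (1993) extended Huber's lower bound to general parametric families, and showed that locally linear estimators cannot be minimax in high dimensions. Minimum distance estimators (Donoho and Liu, 1988), projection estimators (Maronna and Yohai, 1993; Adrover and Yohai, 2002) and Tukey's median (Chen and Tyler, 2002) have biases that do not grow with $p$. For small $\varepsilon$, their bounds are at best about twice the lower bound.

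More recent work has concentrated on $P=N(\beta,I)$. Chen, Gao and Ren (2018) identified the minimax rate $\varepsilon+\sqrt{p/n}$. Diakonikolas et al. (2018) came within a factor $\sqrt2$ of the lower bound for small $\varepsilon$. This is the factor in Jung's inequality between the radius and the half-diameter of a set. Gupta, Hopkins and Price (2024) proved that Jung's factor is unavoidable in a related problem, where only the covariance is bounded and observations may be replaced. To our knowledge, the minimax bias under (1.1) has remained unknown for $p>1$, even at $N(\beta,I)$.

In this article we show that no factor is lost. The lower bound is exact for location and for regression whenever the noise vector, or the covariate vector, is spherical.

One of our finite sample estimators follows the Bayesian empirical likelihood (BEL) approach that Yang and He (2012) developed for quantile regression. They place nonsmooth restrictions on residual signs into the empirical likelihood of Owen (1988), and explore a posterior in place of maximizing the likelihood directly. Under (1.1) the restrictions become inequalities, as in Canay (2010), and the parameter is only partially identified. Using the posterior then brings a statistical gain. A maximizer of the likelihood can have twice the optimal bias, while a suitable Bayes rule balances all parameters that fit the data.

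The geometric step adapts the spherical Voronoi argument by which Linhart (1977) proved that segments minimize mean width among convex sets of given circumradius. To obtain remainders of the right order, we show that logarithmically many cells suffice, and that three suffice for location.

Section 2 constructs the BEL estimator, and Section 3 states the main results. Section 4 gives comparisons and two negative results. Section 5 applies the method to polynomial-time estimation, and Section 6 lists what remains open. All proofs are in the Appendix.

## 2. Bayesian empirical likelihood for contaminated models

Let $Z_1,\dots,Z_n$ be a random sample from (1.1), with empirical distribution $Q_n$. Throughout, $p\ge2$ and $|\cdot|$ is the Euclidean norm. We consider two models, each with an estimating function $S(z,t)$, $t\in\mathbb R^p$.

* **Location.** $Z=\beta+U$, where the density of $U$ is a nonincreasing function of $|U|$. Put $S(z,t)=z-t$.
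* **Regression.** $Z=(X,Y)$ and $Y=X^\top\beta+e$. Here $X$ is spherically symmetric with $P(X=0)=0$, and $e$ is independent of $X$ with a symmetric unimodal density. Put $S(z,t)=\operatorname{sign}(y-x^\top t)\,x$.

No moments are assumed. Elliptical models with a known shape matrix reduce to these by a linear transformation.

Let $G_P$ be the distribution function of $|U_1|$ in the location model, and of $|e/X_1|$ in the regression model. On $[0,\infty)$ it is continuous and concave, with $G_P(0)=0$. It is therefore strictly increasing until it reaches one. Define

$$b_P(\varepsilon)=G_P^{-1}\Big(\frac{\varepsilon}{1-\varepsilon}\Big),\qquad 0\le\varepsilon<1/2, \tag{2.1}$$

and $b_P(\varepsilon)=\infty$ for $\varepsilon\ge1/2$. In the location model, this is the maximum bias of the median of a single coordinate.

We treat $\theta=(P,\varepsilon)$, with $\varepsilon\in[0,1]$, as the unknown, and write $\beta_\theta=\beta(P)$. Put

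$$D_\theta(s)=(1-\varepsilon)\{1+G_P(s)\}-1\in[-1,1].$$

This function is nondecreasing, and for $r\ge0$,

$$D_\theta(s)\le r\quad\text{implies}\quad s\le b_P(\varepsilon+r). \tag{2.2}$$

Model (1.1) is equivalent to $Q\ge(1-\varepsilon)P$. We impose this inequality on the class $\mathcal A_k$ of sets $\{z:S(z,t)\in C\}$, where $t\in\mathbb R^p$ and $C$ is an intersection of at most $k$ open halfspaces with the origin on their boundaries. For a tolerance $\eta>0$, the empirical likelihood ratio is

$$\mathcal R(\theta)=\max\Big\{\prod_{i=1}^n nw_i:\ w_i\ge0,\ \sum_iw_i=1,\ \sum_iw_i1_A(Z_i)\ge(1-\varepsilon)P(A)-\eta\ \text{ for all }A\in\mathcal A_k\Big\}. \tag{2.3}$$

We set $\mathcal R(\theta)=0$ if no weights are feasible. A prior $\Pi$ gives the working posterior $\Pi_n(d\theta)\propto\mathcal R(\theta)\Pi(d\theta)$.

The BEL estimator $\hat\beta$ is any minimizer of the posterior risk

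$$t\mapsto\int\!\!\int_0^{|\beta_\theta-t|}e^{\lambda D_\theta(s)}\,ds\;\Pi_n(d\theta),\qquad\lambda=n\eta. \tag{2.4}$$

This risk is convex in $t$. With $\lambda=0$ its minimizer would be the spatial median of the posterior. The exponential factor strengthens the pull of a parameter once $t$ is farther from it than the optimal bias.

## 3. Bias properties

### 3.1. The minimax bias

For a functional $T$, let

$$B_T(P,\varepsilon)=\sup_{P',H}\big|T\{(1-\varepsilon)P'+\varepsilon H\}-\beta(P')\big|,$$

where $P'$ ranges over the laws that differ from $P$ only in $\beta$. For an equivariant $T$, this is the usual maximum bias.

**Theorem 3.1.** *In either model, every functional satisfies $B_T(P,\varepsilon)\ge b_P(\varepsilon)$ for $\varepsilon<1/2$. There is a single functional $T^*$ such that*

$$B_{T^*}(P,\varepsilon)=b_P(\varepsilon)\qquad\text{for all }P\text{ in the model and all }\varepsilon<1/2.$$

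The first assertion is the bound of Huber (1964) and He and Simpson (1993). The second is new.

**Remark 3.1.** The proof shows that the closed balls with centers $\beta(P)$ and radii $b_P(\varepsilon)$, over all pairs with $(1-\varepsilon)P\le Q$ and $\varepsilon<1/2$, have a common point. We take $T^*(Q)$ to be the circumcenter of their intersection. On the contamination neighborhoods, $T^*$ is then equivariant under shifts of $\beta$, rotations and changes of scale.

**Remark 3.2.** The lower bound comes from a law $Q$ that is compatible with two parameters at distance $2b_P(\varepsilon)$. With high probability, both have $\mathcal R=1$. Maximizing (2.3) can therefore double the bias, even when $\varepsilon$ is known.

### 3.2. A finite sample bound for the Bayes rule

Let $\theta_0=(P_0,\varepsilon_0)$ be the true value, with $\varepsilon_0<1/2$ and $\beta_0=\beta(P_0)$. In this subsection we take

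$$k=\lceil2\log n\rceil,\qquad\eta=\sqrt{p/n}\,\log n.$$

**Assumption 3.1.** The prior is defined on a separable metric space on which $\beta$, $\varepsilon$ and $P$ are continuous, the last in total variation. The prior law of $\beta$ has no atoms and has a finite mean.

**Assumption 3.2.** The set

$$\mathcal N=\{\theta:\ d_{\rm TV}(P,P_0)\le\eta/2,\ \varepsilon_0\le\varepsilon\le\varepsilon_0+\eta\}$$

has prior probability at least $e^{-n\eta^2}$.

For example, let $P=N(\beta,\sigma^2I)$. Take independent priors with $\beta\sim N(0,I)$, $\varepsilon$ uniform on $[0,1]$, and $\sigma$ uniform on a fixed compact subinterval of $(0,\infty)$ containing the true value. Then $-\log\Pi(\mathcal N)=O(p\log n+|\beta_0|^2)$. Assumption 3.2 thus holds for large $n$ whenever $|\beta_0|^2\le p\log n$.

**Theorem 3.2.** *There is an absolute constant $n_0$ such that, in either model, under Assumptions 3.1 and 3.2, for all $n\ge n_0$ and all $H$,*

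$$|\hat\beta-\beta_0|\le b_{P_0}(\varepsilon_0+r_n),\qquad r_n=(3k+7)\eta=O\big(\sqrt{p/n}\,\log^2n\big),$$

*with probability at least $1-\exp(-p\log^2n/8)$.*

Sampling error thus acts as a small increase in the contamination level, and it leaves the leading constant unchanged.

### 3.3. A version without a prior

We can also keep all the maximizers of (2.3), over the whole nonparametric model. Given $r\ge0$, let $\tilde\beta$ be any point such that

$$D_\theta(|\beta_\theta-\tilde\beta|)\le r\qquad\text{for every }\theta\text{ with }\mathcal R(\theta)=1. \tag{3.1}$$

**Theorem 3.3.** *In the location model, let $k=3$ and $r=3\eta$. In the regression model, let $k\ge3$ and $r=k\eta+2(2/3)^k$. Then (3.1) has a solution for every sample. If*

$$\eta=C\sqrt{\{pk\log k+\log(1/\alpha)\}/n}$$

*for a large enough absolute constant $C$, then with probability at least $1-\alpha$ every solution satisfies*

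$$|\tilde\beta-\beta_0|\le b_{P_0}(\varepsilon_0+r).$$

This estimator uses no knowledge of $P_0$ or $\varepsilon_0$. For fixed $\alpha$, we can make $r\to0$ whenever $p/n\to0$, by letting $k$ grow slowly in the regression model.

**Corollary 3.4.** *Let $P=N(\beta,I)$, $\varepsilon\le0.4$ and $\alpha<1/2$. Let $\rho^*$ be the infimum of the radii that an estimator can guarantee with probability $1-\alpha$, uniformly over $\beta$ and $H$. There are absolute constants $c,C>0$ such that, if $p+\log(1/\alpha)\le cn$, then*

$$0\le\rho^*-\Phi^{-1}\Big(\frac1{2(1-\varepsilon)}\Big)\le C\sqrt{\frac{p+\log(1/\alpha)}n}.$$

The order of the remainder cannot be improved, as the case $\varepsilon=0$ shows.

## 4. Comparisons and limits

### 4.1. The normal model

For standard normal $X$ and $e$, the ratio $e/X_1$ is Cauchy. The minimax bias in regression is therefore $\tan[\pi\varepsilon/\{2(1-\varepsilon)\}]$, in every dimension. Table 1 evaluates this formula and its location counterpart. For comparison, it includes the bias $\Phi^{-1}[(1+\varepsilon)/\{2(1-\varepsilon)\}]$ of Tukey's median, which breaks down at $\varepsilon=1/3$.

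*Table 1. Maximum bias at the standard normal model.*

| $\varepsilon$ | 0.05 | 0.10 | 0.20 | 0.30 | 0.40 |
|---|---|---|---|---|---|
| Location, Tukey's median | 0.132 | 0.282 | 0.674 | 1.465 | $\infty$ |
| Location, bound with Jung's factor $\sqrt2$ | 0.093 | 0.198 | 0.451 | 0.800 | 1.368 |
| Location, $T^*$ | 0.066 | 0.140 | 0.319 | 0.566 | 0.967 |
| Regression, $T^*$ | 0.083 | 0.176 | 0.414 | 0.797 | 1.732 |

### 4.2. Unknown shape and total variation

Tukey's median and the projection estimators are affine equivariant, while $T^*$ is not. The next result shows that Theorem 3.1 cannot hold with an affine equivariant $T^*$. It also shows that the form of (1.1) matters.

**Proposition 4.1.** *Consider location in the plane, and let $\varepsilon\to0$.*

*(i) If $P$ is uniform on the unit disc, every affine equivariant $T$ satisfies*

$$B_T(P,\varepsilon)\ge\Big\{\frac{16}{9\sqrt3}+o(1)\Big\}b_P(\varepsilon),\qquad\text{where }\frac{16}{9\sqrt3}>1.$$

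*(ii) Over the neighborhoods $d_{\rm TV}\{Q,N(\beta,I)\}\le\varepsilon$, every functional has maximum bias at least $\{2/\sqrt3+o(1)\}\Phi^{-1}(1/2+\varepsilon)$. The univariate median has maximum bias $\Phi^{-1}(1/2+\varepsilon)$.*

## 5. An application to polynomial-time estimation

Since three cells suffice for location, a finite list of candidate parameters can be checked by examining its pairs and triples. A short list can in turn be found from the data.

**Theorem 5.1.** *Fix $\gamma\in(0,1)$, and let $P=N(\beta,I)$. There is a randomized algorithm that, given $\varepsilon<1/2$, uses $C_\gamma p^{O(1/\gamma^2)}$ observations and arithmetic operations, and returns $\bar\beta$ with*

$$|\bar\beta-\beta|\le b_P(\varepsilon+3\gamma)+\gamma$$

*with probability at least $0.9$.*

At every fixed contamination level in $(0,1/2)$, the factor $\sqrt2$ can thus be replaced by any constant larger than one. The running time of Diakonikolas et al. (2018) is also polynomial in $1/\varepsilon$, which we do not claim.

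We obtain the list from Hermite moments. This idea is due to earlier work on list decoding (Diakonikolas, Kane and Stewart, 2018), and Chen, Compton, Kane and Li (2025) obtain lists of arbitrarily high accuracy. The Appendix gives a short proof of the version we need. The new step is the passage from a list to an estimate with minimax bias.

## 6. Discussion

In spherical models, the minimax bias under Huber's contamination is determined by two points. Several compatible parameters must share one unit of probability, and this prevents them from spreading out as a regular simplex does. The empirical likelihood measures compatibility, and the Bayes rule finds a point that serves all compatible parameters at once.

Three questions remain. Proposition 4.1 does not determine the minimax bias of affine equivariant estimators at the normal distribution. The regression remainder in Theorem 3.3 contains logarithmic factors that may be unnecessary. Finally, we give no mixing bound for sampling from $\Pi_n$, so Theorem 5.1 is our only computational guarantee.

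## Appendix: Proofs

### A.1. Preparatory results

For a cone $C$, let $\omega(C)$ be its standard Gaussian measure. This is also the fraction of the unit sphere that it covers.

**Lemma A.1.** *In either model, let $\beta(P)=t+bu$ with $b>0$ and $|u|=1$, and write $S=S(Z,t)$.*

*(i) Over unit vectors $v$, the probability $P(v^\top S>0)$ is largest at $v=u$, where it equals $\{1+G_P(b)\}/2$.*

*(ii) If $C$ is an open convex cone with $u\in C\subset\{s:u^\top s>0\}$, then*

$$P(S\in C)\ge\omega(C)\{1+G_P(b)\}. \tag{A.1}$$

*Proof.* The direction $S/|S|$ has a density $g(u^\top s)$ with respect to the uniform law on the sphere, with $g$ nondecreasing. In the location model, if $U$ has density $f(|U|^2)$, then

$$g(c)\propto\int_0^\infty f(x^2-2xbc+b^2)\,x^{p-1}dx,$$

and $f$ is nonincreasing. In the regression model, the direction $s$ arises from $X/|X|=s$ with a positive residual, or from $X/|X|=-s$ with a negative one. Hence $g(c)=2EF(b|X|c)$, where $F$ is the distribution function of $e$.

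Monotonicity of $g$ shows that the hemisphere centered at $u$ has the largest probability. That probability is $P(U_1>-b)$ or $EF(b|X_1|)$, respectively. This proves (i).

For (ii), write $s=u\cos\phi+v\sin\phi$ with $v$ a unit vector orthogonal to $u$. For each $v$, the cone corresponds to an interval $0\le\phi<\phi_v\le\pi/2$. The function $g(\cos\phi)$ is nonincreasing. Its average over this interval, with weight $\sin^{p-2}\phi$, is therefore at least its average over $[0,\pi/2)$. The latter equals $1+G_P(b)$ by (i). Integrating over $v$ gives (A.1). ∎

Let $\mathcal U$ be a set of unit vectors. A *$k$-system from $\mathcal U$* consists of at most $k$ vectors $u_j\in\mathcal U$ and disjoint cones $C_j$, with two properties. Each $C_j$ is an intersection of at most $k$ open halfspaces through the origin. Each pair $(u_j,C_j)$ satisfies (A.1) for all $t$, all $b>0$ and all $P$ with $\beta(P)=t+bu_j$. The *mass* of the system is $\sum_j\omega(C_j)$.

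**Lemma A.2.** *The following hold in either model.*

*(i) If $\mathcal U$ is finite and $0\in\operatorname{conv}\mathcal U$, there is a $|\mathcal U|$-system of mass one.*

*(ii) Let $0\le\delta<1/5$. Suppose that for each $c\in\mathbb R^p$ some $u\in\mathcal U$ has $u^\top c\ge-\delta|c|$. Then for every $k\ge1$ there is a $k$-system of mass at least $1-\max\{(2/3)^k,\sqrt{5\delta}\}$.*

*Proof.* For distinct unit vectors $u_1,\dots,u_l$, put

$$C_j=\{s:\ u_j^\top s>0\text{ and }u_j^\top s>u_i^\top s\text{ for all }i\ne j\}.$$

These cones are disjoint, and $u_j\in C_j$. By Lemma A.1 they form an $l$-system. Its mass is $1-\omega(K_l)$, where

$$K_l=\{s:u_j^\top s<0\text{ for all }j\le l\}.$$

Under (i), using all of $\mathcal U$ makes $K_l$ empty.

For (ii), we choose the vectors successively, starting from $K_0=\mathbb R^p$. Suppose that $m=\omega(K_l)>\sqrt{5\delta}$. Let $c$ be the mean of the standard Gaussian law conditioned on $K_l$. Projecting on the direction of $c$ gives $m|c|\le(2\pi)^{-1/2}$. Choose $u_{l+1}\in\mathcal U$ with $u_{l+1}^\top c\ge-\delta|c|$.

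By Grünbaum's inequality, a closed halfspace containing the mean of a log-concave density has probability at least $1/e$ (Lovász and Vempala, 2007). Thus $K_l\cap\{s:u_{l+1}^\top s\ge-\delta|c|\}$ has Gaussian measure at least $m/e$. The slab $\{-\delta|c|\le u_{l+1}^\top s<0\}$ has measure at most

$$\frac{\delta|c|}{\sqrt{2\pi}}\le\frac{\delta}{2\pi m}\le\frac m{10\pi}.$$

Since $1/e-1/(10\pi)>1/3$, we obtain $\omega(K_{l+1})\le2m/3$. In particular, $u_{l+1}$ differs from the earlier vectors. We stop after $k$ steps, or as soon as $\omega(K_l)\le\sqrt{5\delta}$. ∎

**Lemma A.3.** *In the location model, if $\mathcal U$ is finite and $0\in\operatorname{conv}\mathcal U$, there is a $3$-system of mass one. It uses two or three vectors, and its cones are $C_j=\{s:u_j^\top s>u_i^\top s\text{ for all }i\ne j\}$.*

*Proof.* Choose $u_1,u_2\in\mathcal U$ with the smallest inner product. If they are antipodal, Lemma A.1 gives the result. Otherwise choose $u_3\in\mathcal U$ with $u_3^\top(u_1+u_2)\le0$. It differs from $u_1$ and $u_2$, and any two of the three pairwise inner products have a nonpositive sum.

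Consider the triangle $u_1u_2u_3$. Its half-sides $|u_i-u_j|/2$ have squares $(1-u_i^\top u_j)/2$. Each square is at most one, and any two have sum at least one. Hence the triangle has no obtuse angle.

The three cones are disjoint and cover almost all of $\mathbb R^p$. By symmetry it suffices to prove (A.1) for $C_1$. Put

$$a=\frac{|u_1-u_2|}2,\quad a'=\frac{|u_1-u_3|}2,\quad v=\frac{u_1-u_2}{2a},\quad v'=\frac{u_1-u_3}{2a'}.$$

Let $\pi x$, with $0<x\le1/2$, be the angle at $u_1$, and let $c=\cos\pi x=v^\top v'$. Then

$$v^\top u_1=a,\qquad v'^\top u_1=a',\qquad\omega(C_1)=(1-x)/2.$$

As the other two angles are not obtuse, $a'\ge ca$ and $a\ge ca'$.

Put $\xi=-v^\top U$ and $\xi'=-v'^\top U$. The event $U+bu_1\in C_1$ is the event $\max(\xi/a,\xi'/a')<b$. It contains the three disjoint events

$$\{\xi<0,\ \xi'<0\},\qquad\{0<\xi<ba,\ \xi'<c\xi\},\qquad\{0<\xi'<ba',\ \xi<c\xi'\}.$$

The first has probability $\omega(C_1)$. Reflection along $v'-cv$ preserves $\xi$ and reverses the sign of $\xi'-c\xi$, so the second has probability $G_P(ba)/4$. Likewise, the third has probability $G_P(ba')/4$. Concavity of $G_P$ now gives

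$$P(S\in C_1)\ge\omega(C_1)+\frac{a+a'}4\,G_P(b).$$

It remains to show that $a+a'\ge2(1-x)$. We may assume that $a'\le a$. Adding $a'^2$ to the square of the third half-side gives

$$q(a,a'):=a^2+2a'^2-2caa'\ge1.$$

The quadratic form $q$ is convex, and $(a,a')/(a+a')$ lies on the segment from $(1,c)/(1+c)$ to $(1/2,1/2)$. Therefore

$$1\le(a+a')^2\max\big\{(1+c)^{-2},\ (3-2c)/4\big\}.$$

Concavity of the cosine on $[0,\pi/2]$ gives $1+c\ge2(1-x)$. Also,

$$3-2c\le1+10x^2\le(1-x)^{-2}.$$

The last inequality is equivalent to $10x(1-x)^2\le2-x$, which holds because $10x(1-x)^2\le40/27<3/2$. Both entries of the maximum are thus at most $\{2(1-x)\}^{-2}$, as required. ∎

**Lemma A.4.** *Suppose that a nonempty family of closed balls has no common point. Then there are a point $t$ and finitely many of the balls, none containing $t$, whose centers $\beta_j$ satisfy $0\in\operatorname{conv}\{(\beta_j-t)/|\beta_j-t|\}$.*

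*Proof.* By compactness, a finite subfamily has no common point. Let its radii be $\rho_j$, and let $t$ minimize $\max_j(|t-\beta_j|-\rho_j)$. The minimum is positive. The first order condition gives the assertion for the indices attaining the maximum. ∎

Finally, the sets in $\mathcal A_k$ are given by a fixed Boolean combination of at most $2k+2$ halfspaces in $\mathbb R^{p+1}$. For $k\ge3$, their VC dimension is thus $O(pk\log k)$. The VC inequality and the bounded difference inequality (Devroye and Lugosi, 2001) give an absolute constant $C_1$ such that, for $y>0$,

$$\Pr\Big\{\sup_{A\in\mathcal A_k}|Q_n(A)-Q(A)|>C_1\sqrt{pk\log k/n}+y\Big\}\le e^{-2ny^2}. \tag{A.2}$$

### A.2. The minimax bias

*Proof of Theorem 3.1.* Let $b=b_P(\varepsilon)$ and fix a unit vector $u$. Let $f^+$ and $f^-$ be densities of the versions of $P$ with parameters $bu$ and $-bu$. By unimodality, $f^+\ge f^-$ where $u^\top S(z,0)>0$, and $f^+\le f^-$ where $u^\top S(z,0)<0$. Lemma A.1(i) gives

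$$\int\max(f^+,f^-)=1+G_P(b)=\frac1{1-\varepsilon}.$$

So $(1-\varepsilon)\max(f^+,f^-)$ is a density that lies in both contamination neighborhoods. Every point is at distance at least $b$ from one of $\pm bu$. This proves the lower bound.

For the upper bound, suppose that the balls in Remark 3.1 have no common point. Lemma A.4 gives a point $t$ and pairs $\theta_j=(P_j,\varepsilon_j)$ with

$$(1-\varepsilon_j)P_j\le Q,\qquad D_j:=D_{\theta_j}(|\beta_{\theta_j}-t|)>0.$$

The directions from $t$ to the $\beta_{\theta_j}$ have the origin in their convex hull. Keep one pair for each direction, and apply Lemma A.2(i). The sets $A_j=\{z:S(z,t)\in C_j\}$ are disjoint, so

$$1\ge\sum_jQ(A_j)\ge\sum_j(1-\varepsilon_j)P_j(A_j)\ge\sum_j\omega(C_j)(1+D_j)>1.$$

This is a contradiction. The intersection is therefore a nonempty compact convex set, and it contains its circumcenter $T^*(Q)$. If $Q$ lies in no contamination neighborhood, define $T^*(Q)$ arbitrarily. ∎

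### A.3. Finite sample bounds

*Proof of Theorem 3.2.* For $n\ge n_0$ we have

$$C_1\sqrt{pk\log k/n}\le\eta/4,\qquad\log(6n)\le n\eta^2,\qquad(2/3)^k\le n^{-1/2}\le\eta.$$

By (A.2) with $y=\eta/4$, with the stated probability,

$$Q_n(A)\ge(1-\varepsilon_0)P_0(A)-\eta/2\qquad\text{for all }A\in\mathcal A_k.$$

We work on this event. Uniform weights are then feasible in (2.3) for every $\theta\in\mathcal N$, so $\mathcal R=1$ on $\mathcal N$ and the posterior is well defined. The risk (2.4) is finite, convex and coercive, and so has a minimizer.

Let $t=\hat\beta$. We may assume that $t\ne\beta_0$. Write

$$d(\theta)=D_\theta(|\beta_\theta-t|),\qquad u(\theta)=\frac{\beta_\theta-t}{|\beta_\theta-t|},\qquad\ell(\theta)=-\log\mathcal R(\theta).$$

The set $\{\beta_\theta=t\}$ has prior probability zero, and we discard it.

*Step 1: tilting the posterior.* Define the probability measure

$$\nu(d\theta)=W^{-1}e^{\lambda d(\theta)-\ell(\theta)}\,\Pi(d\theta),$$

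with normalizing constant $W$. The loss in (2.4) has a bounded gradient, so we can differentiate under the integral. The first order condition is $\int u\,d\nu=0$.

For $\theta\in\mathcal N$, Lemma A.1(i) gives

$$1+G_P(|\beta_\theta-t|)\ge2P\{u(\theta_0)^\top S(Z,t)>0\}\ge1+G_{P_0}(|\beta_0-t|)-\eta.$$

Since $\varepsilon\le\varepsilon_0+\eta$, it follows that $d(\theta)\ge d(\theta_0)-3\eta$ on $\mathcal N$. Assumption 3.2 and $\lambda=n\eta$ then give

$$\log W\ge\lambda\{d(\theta_0)-4\eta\}.$$

Let $\Gamma=\{\theta:e^{\lambda d(\theta)-\ell(\theta)}\ge W/(6n)\}$. Then $\nu(\Gamma^c)\le1/(6n)$. With $d^*=d(\theta_0)-5\eta$, we have

$$d(\theta)\ge d^*+\ell(\theta)/\lambda\qquad\text{for }\theta\in\Gamma. \tag{A.3}$$

*Step 2: selecting parameters.* The mean of $u$ under $\nu(\cdot\mid\Gamma)$ has norm at most $1/(6n-1)\le1/(5n)$. Hence Lemma A.2(ii) applies to $u(\Gamma)$ with $\delta=1/(5n)$. It gives at most $k$ parameters $\theta_j=(P_j,\varepsilon_j)\in\Gamma$, disjoint sets $A_j\in\mathcal A_k$ and numbers $\omega_j\ge0$ such that

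$$(1-\varepsilon_j)P_j(A_j)\ge x_j:=\omega_j\{1+d(\theta_j)\},\qquad1-\eta\le\sum_j\omega_j\le1.$$

*Step 3: using the likelihood.* Let $w$ be the maximizing weights in (2.3) at $\theta_j$, and put $\ell_j=\ell(\theta_j)$. The squared Hellinger distance is at most the Kullback–Leibler divergence, so

$$\sum_i(\sqrt{w_i}-n^{-1/2})^2\le\ell_j/n.$$

The weights give $A_j$ mass at least $(x_j-\eta)_+$. By the triangle inequality,

$$\sqrt{Q_n(A_j)}\ge\sqrt{(x_j-\eta)_+}-\sqrt{\ell_j/n}.$$

Now use $(a-b)_+^2\ge a^2-2ab$ for $a,b\ge0$, the bound $x_j\le2\omega_j$, and (A.3). We obtain

$$Q_n(A_j)\ge\omega_j(1+d^*)+\frac{\omega_j\ell_j}\lambda-2\sqrt{\frac{2\omega_j\ell_j}n}-\eta\ge\omega_j(1+d^*)-\frac{2\lambda}n-\eta,$$

where the last step completes the square. Sum over $j$, and use $\lambda=n\eta$ and $1+d^*\le2$. This gives

$$1\ge1+d^*-2\eta-3k\eta.$$

Hence $d(\theta_0)\le(3k+7)\eta$, and (2.2) completes the proof. ∎

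*Proof of Theorem 3.3.* By the inequality of arithmetic and geometric means, $\mathcal R(\theta)=1$ exactly when uniform weights are feasible. Each constraint in (3.1) defines a closed ball centered at $\beta_\theta$, or all of $\mathbb R^p$.

Suppose that there is no solution. Lemma A.4 gives a point $t$ and parameters $\theta_j$ with $\mathcal R(\theta_j)=1$ and $D_{\theta_j}(|\beta_{\theta_j}-t|)>r$. In particular, $r<1$. Apply Lemma A.3 in the location model, and Lemma A.2(ii) with $\delta=0$ in the regression model. We obtain a $k$-system of mass at least $1-\kappa$, where $\kappa=0$ or $\kappa=(2/3)^k$, respectively. With $A_j=\{z:S(z,t)\in C_j\}$,

$$1\ge\sum_jQ_n(A_j)>(1-\kappa)(1+r)-k\eta\ge1+r-2\kappa-k\eta=1.$$

This contradiction proves existence. By (A.2), $\mathcal R(\theta_0)=1$ with probability at least $1-\alpha$. On that event, (3.1) and (2.2) give the error bound. ∎

*Proof of Corollary 3.4.* The function $b_P(\varepsilon)=\Phi^{-1}[1/\{2(1-\varepsilon)\}]$ is Lipschitz on $[0,0.45]$, so Theorem 3.3 gives the upper bound. For the lower bound, sample from the common law constructed in Section A.2. For one of its two parameters, any estimator has error at least $b_P(\varepsilon)$ with probability at least $1/2$. ∎

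### A.4. The negative results

*Proof of Proposition 4.1.* Let $u_1,u_2,u_3$ be unit vectors with sum zero, and let $h\downarrow0$. Every point is at distance at least $h$ from one of the points $hu_j$.

(i) Let $E_j$ be the ellipse of area $\pi$ with center $hu_j$ and semiaxis $1-h/2$ along $u_j$. At angle $\phi$ from $u_j$, its radial function about the origin is

$$1+h\big(\cos\phi-\tfrac12\cos2\phi\big)+O(h^2).$$

In a unit direction $s$, put $c_j=u_j^\top s$, so that the bracket equals $\tfrac12+c_j-c_j^2$. The brackets for $i$ and $j$ differ by $(c_i-c_j)(1+c_l)$, where $l$ is the third index. The largest bracket thus belongs to the nearest $u_j$. Hence the union of the ellipses has area

$$\pi+3h\int_{-\pi/3}^{\pi/3}\big(\cos\phi-\tfrac12\cos2\phi\big)\,d\phi+O(h^2)=\pi+\frac{9\sqrt3}4h+O(h^2).$$

The uniform law $Q$ on this union is an $\varepsilon$-contamination of the uniform law on each $E_j$, with

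$$\frac{\varepsilon}{1-\varepsilon}=\frac{9\sqrt3}{4\pi}h+O(h^2).$$

By continuity, every small $\varepsilon$ arises in this way. Since $G_P(b)=4b/\pi+O(b^3)$, we have $b_P(\varepsilon)=9\sqrt3\,h/16+O(h^2)$. On the other hand, $T(Q)$ is at distance at least $h$ from the center of some $E_j$. Mapping this ellipse to the disc gives $B_T(P,\varepsilon)\ge h-O(h^2)$.

(ii) Let $\varphi$ be the standard normal density. In $L^1$, the density of $N(hu_j,I)$ is $\varphi(z)(1+hu_j^\top z)+o(h)$. The pointwise median of the three densities is therefore $\varphi(1+hM)+o(h)$, where $M(z)$ is the median of the three numbers $u_j^\top z$. As $M$ is odd, this function has integral $1+o(h)$. Normalize it to obtain a law $Q$.

We have

$$\sum_j|u_j^\top z-M(z)|=\tfrac12\sum_{i<j}|(u_i-u_j)^\top z|,\qquad|u_i-u_j|=\sqrt3.$$

By symmetry, for each $j$,

$$d_{\rm TV}\{Q,N(hu_j,I)\}=\frac{\sqrt3}2\cdot\frac h{\sqrt{2\pi}}+o(h).$$

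The claim follows from $\Phi^{-1}(1/2+\varepsilon)\sim\sqrt{2\pi}\,\varepsilon$. ∎

### A.5. The algorithm

*Proof of Theorem 5.1.* Let $m=\lceil36/\gamma^2\rceil$. We use three independent samples of size $n=C_\gamma p^{4m}$, and call an observation clean if it was drawn from $P$. For large $C_\gamma$, the events used below hold together with probability at least $0.9$. One of them is that at least a third of each sample is clean.

*Step 1: a rough center.* We use the following result of Charikar, Steinhardt and Valiant (2017). If at least a third of $n\ge Cp$ points are a sample from $N(\beta,I)$, a polynomial-time algorithm returns at most $C_0$ points, one of which is within $C_0$ of $\beta$ with high probability. Here $C$ and $C_0$ are absolute constants. Apply it to the first sample, and carry out Step 2 with each returned point as the origin. We analyze a run in which $|\beta|\le C_0$.

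*Step 2: a short list.* Let $E_0$ and $E_\beta$ denote expectation under $N(0,I)$ and $N(\beta,I)$. Let $\mathbf h(z)$ be the vector of orthonormal Hermite polynomials of degree at most $2m$. It has at most $(p+1)^{2m}$ entries.

Gaussian hypercontractivity states that $\|q\|_j\le(j-1)^m\|q\|_2$ under $E_0$, for $j\ge2$ and $\deg q\le2m$. Together with the Cauchy–Schwarz inequality, it gives $E_\beta q^2\le9^me^{C_0^2/2}E_0q^2$. It also bounds the variances of the entries of $\mathbf h\mathbf h^\top$ under $E_\beta$ by a constant depending only on $m$.

Let $\mathcal I$ index the clean points of the second sample. By Chebyshev's inequality, their average of $\mathbf h\mathbf h^\top$ is within one of its mean in Frobenius norm, with high probability. Thus, for a constant $B=B(m)$ and all $q$ of degree at most $2m$,

$$E_\beta q^2-E_0q^2\le\frac1{|\mathcal I|}\sum_{i\in\mathcal I}q(Z_i)^2\le B\,E_0q^2. \tag{A.4}$$

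For $a\in[0,1]^n$ and a constant $\zeta\in(0,1)$ chosen below, put

$$g(a)=\frac1n\sum_ia_i\mathbf h(Z_i),\qquad J(a)=\frac1n\sum_ia_i-\zeta|g(a)|^2.$$

We require $a_i=0$ when $|Z_i|>n$, which with high probability affects no clean point. Then $J$ is a concave quadratic with polynomially bounded coefficients. A gradient method finds, in polynomial time, a point $a$ whose value is within $\zeta$ of the maximum.

Comparison with the zero vector gives $|g(a)|^2\le2/\zeta$. Let $s=n^{-1}\sum_{i\in\mathcal I}(1-a_i)$. Raising all clean weights to one changes $g$ by at most $\sqrt B$, by (A.4). Comparison with those weights gives

$$s\le\zeta(1+B)+2\sqrt{2\zeta B}.$$

Let $h_j$ be the normalized univariate Hermite polynomial of degree $j$. Choose $\zeta=\zeta(m)$ small enough that this bound ensures $sB\,E_0h_m^4\le1$.

For $1\le j\le2m$, let $T_j$ be the symmetric tensor satisfying

$$\langle T_j,v^{\otimes j}\rangle=\frac1n\sum_ia_ih_j(v^\top Z_i)\qquad\text{for }|v|=1.$$

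Its Frobenius norm is the norm of the degree $j$ part of $g(a)$. Regard $T_j$ as a $p\times p^{j-1}$ matrix, and put $M=\sum_jT_jT_j^\top$. Then $\operatorname{tr}M\le2/\zeta$.

Expand $h_m^2=1+\sum_{j=1}^{2m}c_jh_j$, and put $\xi=1/\sum_j|c_j|$. Let $V$ be spanned by the eigenvectors of $M$ with eigenvalue above $\xi^2$. Its dimension is at most $2/(\zeta\xi^2)$, which depends only on $\gamma$.

For a unit vector $v\perp V$, we have $|\langle T_j,v^{\otimes j}\rangle|\le\xi$. By the expansion of $h_m^2$, the Cauchy–Schwarz inequality and (A.4),

$$\frac1n\sum_{i\in\mathcal I}h_m(v^\top Z_i)^2\le\frac1n\sum_ia_ih_m(v^\top Z_i)^2+\sqrt{sB\,E_0h_m^4}\le3.$$

The addition formula for Hermite polynomials gives

$$E_\beta h_m(v^\top Z)^2=\sum_{j=0}^m\binom mj\frac{(v^\top\beta)^{2j}}{j!}\ge1+m(v^\top\beta)^2.$$

With (A.4) and $|\mathcal I|\ge n/3$, these bounds yield $m(v^\top\beta)^2\le9$. Hence $\beta$ is within $\gamma/2$ of $V$.

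Take a $\gamma/2$-net of the ball of radius $C_0$ in $V$, and combine the nets from all runs. The resulting list has size bounded in terms of $\gamma$, and it contains a point $\beta'$ with $|\beta'-\beta|\le\gamma$.

*Step 3: the final estimate.* Let $Q_n$ now refer to the third sample. Retain a candidate $y$ if

$$Q_n(A)\ge(1-\varepsilon)\,N(y,I)(A)-\gamma$$

whenever $A$ is the open Voronoi cell of $y$ within a pair or triple of candidates. The number of these cells depends only on $\gamma$. With high probability, $|Q_n(A)-Q(A)|\le\gamma/2$ for all of them. Since $d_{\rm TV}\{N(\beta',I),N(\beta,I)\}\le\gamma/\sqrt{2\pi}<\gamma/2$, the candidate $\beta'$ is retained. The strict inequality leaves room to compute the normal probabilities approximately from above.

Return the center $\bar\beta$ of the smallest ball containing the retained candidates, and let $\rho$ be its radius. If $\rho>0$, the directions from $\bar\beta$ to the retained candidates on the boundary have the origin in their convex hull. These candidates are equidistant from $\bar\beta$. The cones of Lemma A.3, shifted to $\bar\beta$, are therefore the Voronoi cells of two or three of them. Adding the corresponding restrictions gives

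$$1\ge(1-\varepsilon)\{1+G_P(\rho)\}-3\gamma.$$

By (2.2), $\rho\le b_P(\varepsilon+3\gamma)$. Finally, $|\bar\beta-\beta|\le\rho+\gamma$. ∎
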